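\documentclass[11pt]{article}
\usepackage[margin=1.05in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}
\newtheorem*{example}{Example}
\numberwithin{equation}{section}
\makeatletter
\renewcommand{\@seccntformat}[1]{\S\csname the#1\endcsname.\quad}
\makeatother
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\CT}{\operatorname*{CT}_{s=0}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fo}{\mathfrak o}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fs}{\mathfrak s}
\newcommand{\bK}{\mathbf K}
\newcommand{\bG}{\mathbf G}
\newcommand{\bH}{\mathbf H}
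\newcommand{\cC}{\mathcal C}
\newcommand{\cO}{\mathcal O}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\A}{\mathbb A}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}

\title{\textbf{The Selberg Trace Formula:\\ Contribution from the Conjugacy Classes\\ (The General Case)}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

Let $G$ be a reductive Lie group and $\Gamma$ a lattice in $G$, subject to the standing assumptions of Osborne and Warner. For instance, $\Gamma$ may be any lattice, arithmetic or not, in a connected semisimple group with finite center and no compact factors. In [11-(d)], those authors partition $\Gamma$ into sets $\Gamma_{\cC,\cC_0}$, indexed by association classes $\cC\succeq\cC_0$ of cuspidal parabolic subgroups, so that the geometric side of the trace formula becomes
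\[
\sum_{\cC_0}\ \sum_{\cC\succeq\cC_0}\bK(\bH:\alpha:\Gamma_{\cC,\cC_0}).
\]
They pose the problem of writing each term by means of weighted orbital integrals, and solve it for $\cC=\cC_0$ (Theorems 5.4 and 6.3 there). In that case all the elements concerned are semisimple. We shall solve it for every $\cC$ and $\cC_0$, giving formulas for the weights and for the coefficients.

Put $\Delta=\Gamma_{\cC,\cC_0}$. Say that a parabolic subgroup $P\ni\gamma$, with unipotent radical $N$, \emph{induces} $\gamma$ if $\fn\subset(\Ad\gamma-1)\fp$. Only finitely many do. Let $h_\gamma(x)$ be the largest of $0$ and the heights of $x$ relative to the maximal cuspidal parabolics that induce $\gamma$. For $u\in G$, form
\[
\zeta^G(u,s)=\sum_{\{\gamma\}_\Gamma\subset\Delta\cap\{u\}_G}\ \int_{G_\gamma/\Gamma_\gamma}e^{-s\,h_\gamma(x_\gamma z)}\,dz
\qquad(x_\gamma\gamma x_\gamma^{-1}=u).
\]
Each term is a covolume times an elementary function of $s$. We prove that the series converges for $\re s>0$ and continues meromorphically past $s=0$. Let $a^G(u)$ be its constant term there. The main result, Theorem 6.1, is that
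\[
\bK(T:\alpha:\Delta)=\sum_{\{u\}_G}\int_{G/G_u}\alpha(xux^{-1})
\Big(\sum_{P,\,k}a^M(u_k)\,p_P\big(T_P-H^0_P(xk)\big)\Big)dx .
\]
Here $T$ is essentially $-\bH$, and $P=MAN$ runs through the cuspidal parabolics modulo $\Gamma$. The index $k$ runs through the finitely many conjugates $kPk^{-1}$ that induce $u$, the element $u_k$ is the Levi component of $k^{-1}uk$, and $p_P$ is an Arthur polynomial.

Three further results come with this.
\begin{itemize}
\item[(1)] The naively truncated trace approaches $\bK$ exponentially fast in \emph{total variation} on compact sets. No smoothness is required of $\alpha$ (\S5).
\item[(2)] For an irreducible lattice, the total variation of $\bK$ on the left translates of a compact set is bounded. The expansion therefore converges absolutely whenever $\alpha$ and its left invariant derivatives are integrable. For a general lattice we lose a logarithmic factor (\S7).
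\item[(3)] For every reductive group over $\Q$, each geometric term of Arthur's trace formula is the constant term of a series of the same kind. This gives an inductive formula for all the unipotent coefficients $a^G(S,u)$ (\S8).
\end{itemize}

Let us compare this with earlier work. For adelic quotients, hence for congruence lattices, Arthur [1-(c), 1-(d)] proved that an expansion in weighted orbital integrals exists. His argument leaves the coefficients of the nonsemisimple classes undetermined. They have been found in rank one (see Hoffmann [7-(a)]), for $Sp(4)$ by Hoffmann and Wakatsuki [8], for the subregular class of $G_2$ by Finis, Hoffmann and Wakatsuki [5], and very recently for all classes of $GL(n)$ by Chaudouard [4-(b)]. For general groups, Hoffmann [7-(b)] proposed a program based on inducing parabolics, damping factors, and mean value formulas on prehomogeneous spaces. It rests on hypotheses, and he carried it out for the principal class and for classical groups of absolute rank at most two. The convergence of the prehomogeneous zeta functions that occur is studied by Finis and Lapid [6-(b)]. The same authors [6-(a)] extended the expansion by geometric classes to smooth integrable test functions (see also Wong [13]). We know of no earlier formula for the coefficients that covers all groups and classes, even for congruence lattices.

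We do not sum the series $\zeta^G(u,s)$. For $GL(n)$, Chaudouard's closed forms are more explicit than what is obtained here. Our series is sometimes a classical prehomogeneous zeta function (see \S6), but we make no such identification in general.

The idea of truncating by the inducing parabolics comes from [7-(b)] and [4-(a)]. The combinatorics in \S5 is Arthur's, and the smoothing used there resembles Bhargava's averaging [2]. What replaces the mean value formulas is Proposition 4.1, an equidistribution estimate in the cusps for functions that are Lipschitz along conjugacy classes and merely measurable across them.

Reduction theory is recalled in \S2, inducing parabolics are discussed in \S3, and the estimate is proved in \S4. The analysis of $\bK$ occupies \S5 and is put in final form in \S6. The last two sections contain the supplements (2) and (3).

\section{Rappel}

This \S\ fixes the notation and collects the reduction theory that we need.

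The group $G$ is in the Harish-Chandra class and $(G,\Gamma)$ is as in [11-(a), 11-(d)], uniform lattices being allowed. ``Cuspidal'' means $\Gamma$-cuspidal, and ``percuspidal'' means minimal cuspidal. If $P=MAN$ is cuspidal, then $\Gamma\cap N$ is a uniform lattice in $N$ and $\Gamma\cap P\subset MN$. With $\Gamma_M$ the image of $\Gamma\cap P$ in $M\cong MN/N$, the pair $(M,\Gamma_M)$ is of the same kind as $(G,\Gamma)$. Its cuspidal parabolics correspond to those of $G$ contained in $P$. For $P=G$ the group $A$ is trivial. Let $r$ be the rank of $\Gamma$.

Fix a maximal compact subgroup $K$, with Cartan involution $\theta$, and an invariant form $\langle\,,\rangle$ on $\fg$ such that $|X|^2=-\langle X,\theta X\rangle$ is positive definite and $\fm\perp\fa$ for every cuspidal $P$. An extension of the Killing form will do. Each $M$ receives the induced form and the image of $K\cap P$. Put $\sigma(k\exp X)=|X|$ for $\theta X=-X$, and $B_\ell=\{g:\sigma(g)\le\ell\}$. We always take $\ell\ge1$. The function $\sigma$ is subadditive, $\|\Ad g\|\le e^{O(\sigma(g))}$, and $B_\ell$ is covered by $e^{O(\ell)}$ left translates of $B_1$.

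For cuspidal $R\subset P$ we have the orthogonal decomposition $\fa_R=\fa_R^P\oplus\fa_P$ and the set $\Sigma_R^P$ of simple roots. As in [1-(a)], $\tau_R^P$ and $\hat\tau_R^P$ are the characteristic functions of the open cones on which the simple roots, respectively the fundamental weights, are positive. A superscript $G$ is omitted, and a subscript $0$ refers to a percuspidal $P_0$. Put $\epsilon_P=(-1)^{\dim\fa_P}$. The half sum of the roots is $\rho_P$, which we also view as a vector in $\fa_P$. For $\beta\in\Sigma_0$, let $Q_\beta\supset P_0$ be the maximal cuspidal parabolic that omits $\beta$.

Put $H_P^0(kman)=-\log a$ and $H_P=H_P^0+c_P$. The constants $c_P$ are fixed in any way such that $H_P$ is the projection of $H_R$ for $R\subset P$, and
\[
H_{\gamma P\gamma^{-1}}(x\gamma^{-1})=\Ad(\gamma)H_P(x)\qquad(\gamma\in\Gamma).
\]
A \emph{truncation parameter} is a family $T=(T_P)$, $T_P\in\fa_P$, compatible with projection and with $\Gamma$-conjugation. These form a finite dimensional vector space, which contains $\rho=(\rho_P)$. The parameter $\bH$ of [11-(d)] is related to $T$ by $\bH(P)-H_{P|A}(x)=H_P(x)-T_P$. Heights and parameters pass to $M$ by projection to the spaces $\fa_R^P$. For maximal $Q$ write $H_Q(x)=h_Q(x)\rho_Q$ and $T_Q=t_Q\rho_Q$. Uniformly in $Q$ and $x$,
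\begin{equation}\label{lip}
|h_Q(yx)-h_Q(x)|\le C\sigma(y).
\end{equation}

We call $T$ \emph{large} if $T=t\rho+X$, with $X$ in a fixed bounded set and $t$ sufficiently large. The letters $C$ and $\eps$ denote positive constants that may change from line to line. They and the implied constants may depend on the data above and on the bound for $X$, but not on $t$ or $\ell$.

Fix a large constant $c_0$. Say that $x$ is \emph{reduced for $P_0$ within $P$} if $\beta(H_0(x))\ge-c_0$ for all $\beta\in\Sigma_0^P$. If $P=G$, we just say reduced for $P_0$. The following facts are standard; see [11-(a), Ch.~2] and [11-(b), \S3].
\begin{itemize}
\item[(R1)] There are finitely many $\Gamma$-classes of cuspidal parabolics, and $M/\Gamma_M$ is compact for the percuspidal ones. Given $x$ and $P$, there is a $P_0\subset P$ for which $x$ is reduced within $P$. Given $x$ and $T$, only finitely many $P$ have $\hat\tau_P(H_P(x)-T_P)=1$.
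\item[(R2)] There is a bounded neighborhood $U$ of $1$ such that, if $x$ is reduced for $P_0$ and $\gamma\in\Gamma\cap x^{-1}Ux$, then $\gamma\in N_0$ (cf.\ [11-(a), p.~47]).
\item[(R3)] The algebra $\fg$ is a direct sum of ideals $\fg_i$, each of one of three kinds (cf.\ [11-(a), pp.~40--41] and [11-(d), \S2]). (a) The ideal $\fg_i$ lies in every cuspidal $\fp$. (b) It has real rank one, $\Ad(\Gamma)|\fg_i$ is a lattice, and each $\fp\cap\fg_i$ is cuspidal for that lattice. (c) It has a $\Q$-form for which $\Ad(\Gamma)|\fg_i$ is arithmetic and each $\fp\cap\fg_i$ is rational.
\end{itemize}
Suppose that $x$ is reduced for $P_0$. After a right translation by $\Gamma$, we may assume that $P_0$ belongs to a fixed finite set and that
\begin{equation}\label{siegel}
x=y_0\exp(-H),\qquad H=H_0(x),\quad\sigma(y_0)\ll1 .
\end{equation}
We also recall that
\begin{equation}\label{int}
\int_{G/\Gamma\cap P_0}\phi(H_0(x))\,dx=\text{const.}\int_{\fa_0}\phi(H)e^{-2\rho_0(H)}\,dH .
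\end{equation}

\begin{lemma}\label{count}
Let $x$ be reduced for $P_0$, let $H=H_0(x)$, and let $\beta\in\Sigma_0$.

\textup{(i)} Uniformly in $g\in G$, $\#(x\Gamma x^{-1}\cap gB_1)\ll e^{2\rho_0(H)}$. Hence $\#(x\Gamma x^{-1}\cap B_\ell)\ll e^{2\rho_0(H)+C\ell}$.

\textup{(ii)} Suppose that $\beta(H)\ge C\ell$. If $x'$ is reduced for $P_0'$ and $\sigma(x'x^{-1})\le\ell$, then $P_0'\subset Q_\beta$. If $\gamma\in\Gamma$ and $\sigma(x\gamma x^{-1})\le\ell$, then $\gamma\in Q_\beta$.
\end{lemma}

\begin{proof}
Assume \eqref{siegel} and put $a=\exp(-H)$.

(i) Cover $B_1$ by finitely many sets $U'$ with $U'^{-1}U'\subset U$. By (R2), $\#(x\Gamma x^{-1}\cap gU')$ is at most the number of points of $a(\Gamma\cap N_0)a^{-1}$ in a fixed compact set. This lattice has covolume $\asymp e^{-2\rho_0(H)}$ and a uniformly bounded fundamental domain.

(ii) We make the argument of [11-(d), Lemma 2.3] quantitative. Let $Q=Q_\beta$, and let $\eta$ run through a finite set of generators of $\Gamma\cap N_Q$. Then $x\eta x^{-1}=\exp O(e^{-\beta(H)})$, so $x'\eta x'^{-1}\in U$. By (R2), $\fn_Q\subset\fn_0'$, and taking orthogonal complements gives $P_0'\subset Q$. Now take $x'=x\gamma$ and $P_0'=\gamma^{-1}P_0\gamma$. The conjugate parabolics $Q$ and $\gamma Q\gamma^{-1}$ both contain $P_0$. They are therefore equal, and $\gamma\in Q$.
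\end{proof}

Write $Y_P=H_P(x)-T_P$. Let $F^P(x,T)$ be $1$ if $\hat\tau_R^P(Y_R)=0$ for every cuspidal $R\subset P$ with $\dim\fa_R^P=1$, and $0$ otherwise. Thus $F(x,T)=1$ means that $h_Q(x)\le t_Q$ for all maximal cuspidal $Q$. The next lemma is the partition of Langlands and Arthur ([1-(a), Lemma 6.4], [11-(b), \S3]). We include a proof adapted to our normalizations.

\begin{lemma}\label{part}
Let $T$ be large.

\textup{(i)} Suppose that $F^R(x,T)=1$ and that $x$ is reduced for $P_0$ within $R$. Then $H=H_0(x)$ satisfies $|H|\ll t+|Y_R|$, and $\beta(H)\ge\beta(T_{P_0})+\beta(Y_R)$ for $\beta\in\Sigma_0\setminus\Sigma_0^R$.

\textup{(ii)} For all $P$ and $x$, $\ \sum_{R\subset P}F^R(x,T)\,\tau_R^P(Y_R)=1$.
\end{lemma}

\begin{proof}
(i) On the $\fa_0^R$-component of $H$, the simple roots are at least $-c_0$ and the fundamental weights are at most $O(t)$. So this component is $O(t)$. Moreover $Y_0-Y_R$ is a nonpositive combination of the roots in $\Sigma_0^R$, so the other simple roots are nonnegative on it.

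(ii) On passing to $M$, we may take $P=G$. The $R$ with $\tau_R(Y_R)=1$ form a finite set containing $G$. Choose one with $|Y_R|$ maximal. Suppose that $F^R=0$. Then for some $R'\subset R$ of corank one, $Y_{R'}-Y_R$ is a positive multiple of a simple root. Consequently $Y_R$ is not the point of the closed chamber of $\fa_{R'}$ nearest to $Y_{R'}$. The nearest point lies in the open chamber of some $R''\supset R'$ and equals $Y_{R''}$. By Pythagoras, $|Y_{R''}|>|Y_R|$, a contradiction. So the sum is at least $1$.

Suppose that $R$ and $R'$ both contribute, and choose $P_0\subset R$ and $P_0'\subset R'$ as in (R1). By (i), $x$ is reduced for both, and Lemma \ref{count}(ii) gives $P_0\subset R'$. Each of $Y_R$, $Y_{R'}$ is then the point of the closed chamber of $\fa_0$ nearest to $Y_0$. They lie in the same open face, whence $R=R'$.
\end{proof}

\section{Inducing Parabolic Subgroups}

In this \S\ we establish two properties of inducing parabolics. One concerns measures and the other is diophantine.

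Let $P$ be any parabolic subgroup of $G$. As in the Introduction, $P$ \emph{induces} $u$ if $u\in P$ and $\fn\subset(\Ad u-1)\fp$. In that case every parabolic containing $P$ also induces $u$, and
\[
\fg_u=((\Ad u-1)\fg)^\perp\subset\fn^\perp=\fp .
\]
We use two facts from the theory of induced classes, due to Lusztig and Spaltenstein [10] for unipotent classes and to Hoffmann in general. They follow from [7-(b), Theorems 1 and 2(iv)], applied to the complex adjoint group.
\begin{itemize}
\item[(I1)] In each coset $gN\subset P$, the elements induced by $P$ form a nonempty Zariski open subset.
\item[(I2)] An element of $G$ is induced by only finitely many parabolic subgroups.
\end{itemize}

Give $G$, $M$ and $A$ the Haar measures determined by $\langle\,,\rangle$. The bilinear form
\[
\omega_u(X,Y)=\langle(\Ad u-1)X,Y\rangle
\]
on $\fg/\fg_u$ is nondegenerate and $G_u$-invariant. The density $|\det\omega_u(X_i,X_j)|^{1/2}$ therefore defines an invariant measure on $G/G_u\cong\{u\}_G$, and this in turn fixes a Haar measure on $G_u$. Let $\nu=\nu_G$ be the sum of these measures over all conjugacy classes. It will be used only on countable unions of classes.

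For cuspidal $P$, normalize $dn$ by $\vol(N/\Gamma\cap N)=1$. Then normalize $dk$, depending on $P$, by
\begin{equation}\label{iwasawa}
dx=e^{2\rho_P(\log a)}\,dk\,dm\,da\,dn\qquad(x=kman).
\end{equation}
Let $I(u,P)$ be the set of $k\in K/K\cap P$ such that $k^{-1}uk$ lies in $MN$ and is induced by $P$. It is finite by (I2). Let $u_k$ be the $M$-component of $k^{-1}uk$, which is defined up to conjugation by $K\cap P$. The next lemma is the familiar integration formula for an induced class. With our measures it contains no constant.

\begin{lemma}\label{ind}
Let $\cO$ be a conjugacy class of $M$, and let $\phi\ge0$ be a Borel function on $G\times K/(K\cap P)$. Then
\[
\int_K\int_{\cO}\int_N\phi(kvnk^{-1},k)\,dn\,d\nu_M(v)\,dk
=\int\sum_{k\in I(u,P),\ u_k\in\cO}\phi(u,k)\,d\nu(u).
\]
\end{lemma}

\begin{proof}
Both sides are measures on the manifold of pairs $(u,xP)$ with $x^{-1}ux\in\cO N$. The right side is $G$-invariant. So is the left, since conjugation by $man$ multiplies $d\nu_M\,dn$ by $e^{2\rho_P(\log a)}$. By (I1), almost every pair is inducing. The orbit of an inducing pair is open, and it is a covering of $\{u\}_G$. It is therefore enough to compare the two densities at an inducing pair $(u,P)$, say with $u=vn$.

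Let $\fs=\{X\in\fp:(\Ad u-1)X\in\fn\}$. The successive quotients of $\fg_u\subset\fs\subset\fp\subset\fg$ are $\fn$ (by way of $\Ad u^{-1}-1$), $\fm/\fm_v$, and $\fg/\fp$. We have $\omega_u(\fs,\fp)=\omega_u(\fp,\fs)=0$, so the matrix of $\omega_u$ is block antitriangular, with middle block $\omega_v$. Also $|\det(\Ad u|\fn)|=1$. Hence the density of $\nu$ is the product of the density of $\nu_M$ and the density on $\fn\oplus\fg/\fp$ defined by the pairing $\langle\,,\rangle$.

Make the same computation for $\langle\,,\rangle$ and the flag $\fn\subset\fp\subset\fg$, and compare with \eqref{iwasawa}. This shows that the density on $\fn\oplus\fg/\fp$ is $dn$ times the image of $dk$ on $G/P$, as required.
\end{proof}

\begin{lemma}\label{dioph}
Fix a cuspidal $P$ and a compact set $\omega\subset N$. There are $C$ and $d\ge1$ with the following property. Let $\gamma\in\Gamma\cap M\omega$ and $\sigma(\gamma)\le\ell$. Then there are a polynomial $D$ on $\fn$, of degree at most $d$ and with $\sup_{|Z|\le1}|D(Z)|=1$, and linear maps $S_Z:\fn\to\fp$, defined and continuous in $Z$ where $D(Z)\ne0$, such that
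\[
\big(\Ad(\gamma\exp Z)^{-1}-1\big)S_Z=\mathrm{id}_{\fn},\qquad
\|S_Z\|\le e^{C\ell}(1+|Z|)^C\,|D(Z)|^{-1}.
\]
In particular, $P$ induces $\gamma\exp Z$ if $D(Z)\neq0$.
\end{lemma}

\begin{proof}
We work in one ideal $\fg_i$ of (R3) at a time, and may suppose that $\fn_i=\fn\cap\fg_i\ne0$. Let $\Theta(Z)$ be the matrix of $\Ad(\gamma\exp Z)^{-1}-1$ on $\fp_i=\fp\cap\fg_i$. Its entries are polynomials of bounded degree with coefficients at most $e^{O(\ell)}$. The map induced on $\fp_i/\fn_i$ does not depend on $Z$. So, by (I1), the rank of $\Theta(Z)$ is maximal exactly when its image contains $\fn_i$. Let $D_i$ be a minor of the largest size that does not vanish identically. Where $D_i(Z)\ne0$, Cramer's rule gives a right inverse on $\fn_i$ of norm at most $e^{C\ell}(1+|Z|)^C|D_i(Z)|^{-1}$.

The largest coefficient of $D_i$ is bounded below independently of $\gamma$. Indeed, in case (b), $\Ad(\gamma)|\fg_i$ lies in a discrete group and in a fixed compact set, so it takes finitely many values. In case (c) we use integral bases, and the coefficients of $D_i$ are then rational numbers with bounded denominators. As the degrees are bounded, the largest coefficient of $\prod D_i$ is bounded below as well. Take for $D$ this product, normalized.
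\end{proof}

\section{An Estimate in the Cusps}

This \S\ is devoted to the estimate on which the rest of the paper depends.

Fix a subset $\Delta\subset\Gamma$, stable under conjugation, such that $(\Delta\cap P)(\Gamma\cap N)=\Delta\cap P$ for every cuspidal $P$. Examples are $\Gamma$ itself and the sets $\Gamma_{\cC,\cC_0}$ (see [11-(d), end of \S2]). The image $\Delta_M$ of $\Delta\cap P$ in $\Gamma_M$ has the same properties. Let $\Omega_P\subset N$ be a bounded fundamental domain for left translation by $\Gamma\cap N$, and put
\[
\Psi_P(x)=\sum_{\gamma\in\Delta\cap P}\int_{\Omega_P}\alpha(x\gamma nx^{-1})\,dn
=\sum_{\delta\in\Delta_M}\int_N\alpha(x\delta nx^{-1})\,dn .
\]
Say that a Borel function $\alpha$ is \emph{of type $\ell$} if it vanishes off $B_\ell$ and
\[
|\alpha|\le1,\qquad|\alpha(e^Xge^{-X})-\alpha(g)|\le|X|\quad(g\in G,\ X\in\fg).
\]
Every element of $C_c^\infty(G)$ is a multiple of such a function. But a function of type $\ell$ may also be carried by a single conjugacy class.

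\begin{proposition}\label{main}
Let $x$ be reduced for $P_0$, and let $H=H_0(x)$, $\beta\in\Sigma_0$, $Q=Q_\beta$. Each of the following is
\[
\ll\exp\big(2\rho_0(H)+C\ell-\eps\beta(H)\big):
\]

\textup{(i)} the number of $\gamma\in\Gamma$ with $\sigma(x\gamma x^{-1})\le\ell$ that are not induced by $Q$;

\textup{(ii)} $|\Psi_P(x)-\Psi_{P\cap Q}(x)|$, where $P\supset P_0$ and $\alpha$ is of type $\ell$.

\noindent In \textup{(ii)} it suffices that $x$ be reduced within $P$.
\end{proposition}

We first treat the situation in which there is a wide gap among the values of the simple roots.

\begin{lemma}\label{gap}
There is a $C_0>1$ with the following property. Let $x$ be reduced for $P_0$, let $H=H_0(x)$, and let $P_0\subset R\ne G$. Let $m\ge\ell$ and $b\ge C_0m$. Suppose that at $H$ the roots in $\Sigma_0^R$ are at most $m$ and the other simple roots are at least $b$. Then the number of $\gamma\in\Gamma$ with $\sigma(x\gamma x^{-1})\le\ell$ that are not induced by $R$ is $\ll e^{2\rho_0(H)-\eps b}$. The same bound holds for $|\Psi_P(x)-\Psi_R(x)|$, if $P\supset R$ and $\alpha$ is of type $\ell$.
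\end{lemma}

\begin{proof}
Write $R=MAN$ and assume \eqref{siegel}. We use $\lesssim$ for an inequality that holds up to a factor $e^{O(m)}$, the constant in the exponent being independent of $C_0$.

Let $H'\in\fa_R$ agree with $H$ on the simple roots outside $\Sigma_0^R$, and put $a=\exp(-H')$. Then $x=ya$ with $\sigma(y)\ll m$, and $2\rho_R(H')=2\rho_0(H)+O(m)$. The function $\alpha'(g)=\alpha(ygy^{-1})$ is Lipschitz along conjugacy classes with constant $\lesssim1$.

Let $\Omega\subset N$ be a compact set containing $1$ and all the $\Omega_P$ with $P\supset R$. The set $x\Omega x^{-1}$ is uniformly bounded. So, by Lemma \ref{count}(ii), every $\gamma$ that is counted, or that contributes to some $\Psi_P(x)$, lies in $R$. It also satisfies $\sigma(a\gamma a^{-1})\ll m$. Call the $\gamma\in\Gamma\cap R$ that satisfy this bound \emph{relevant}. Since $\Omega_P$ and $\Omega_R$ both have mass $1$,
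\begin{equation}\label{osc}
|\Psi_P(x)-\Psi_R(x)|\le\sum_{\gamma\ \mathrm{relevant}}\big(\text{oscillation of $\alpha'$ on }a\gamma\Omega a^{-1}\big).
\end{equation}

The image $\delta\in\Gamma_M$ of a relevant $\gamma$ has $\sigma(\delta)\ll m$, so there are $\lesssim1$ such images. Fix one. Choose $\gamma_0\in\Gamma\cap\delta\omega$, where $\omega$ is compact and $\omega(\Gamma\cap N)=N$. Let $D$ and $S_Z$ be attached to $\gamma_0$ by Lemma \ref{dioph}, and use $Z\mapsto\gamma_0\exp Z$ as a coordinate on $\delta N$.

For a relevant $\gamma\in\delta N$, the point $a\gamma a^{-1}$ has a coordinate $Z_\gamma$ with $|Z_\gamma|\lesssim1$. Every root in $\fn$ is at least $b$ at $H'$, and the group law of $N$ is polynomial. Hence $a\gamma\Omega a^{-1}$ lies in a ball $E_\gamma$ about $Z_\gamma$ of radius $\lesssim e^{-b}$. If $C_0$ is large, $D$ varies by at most $\frac12e^{-b/2}$ on $E_\gamma$. The subsets $a\gamma\Omega_Ra^{-1}\subset E_\gamma$ are pairwise disjoint and have volume $\asymp e^{-2\rho_R(H')}$. In particular, there are $\lesssim e^{2\rho_0(H)}$ relevant $\gamma$.

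Call $\gamma$ \emph{bad} if $|D(Z_\gamma)|<e^{-b/2}$. The Remez inequality of [3] states that, for any ball $E\subset\fn$,
\[
\vol\{Z\in E:|D(Z)|\le\eta\sup\nolimits_E|D|\}\ll\eta^{1/d}\vol(E).
\]
Apply it to a ball of radius $\lesssim1$ that contains the unit ball and all the $E_\gamma$. It follows that the number of bad $\gamma$ is $\lesssim e^{2\rho_0(H)-b/2d}$.

If $\gamma$ is not bad, then $R$ induces $a\gamma a^{-1}$, and hence $\gamma$. Moreover $\|S_Z\|\lesssim e^{b/2}$ on $E_\gamma$. Let $g(s)=\gamma_0\exp Z(s)$, $0\le s\le1$, describe a segment in $E_\gamma$, and put $X=S_{Z}(g^{-1}g')$. Then $g'=Xg-gX$ and $|X|\lesssim e^{-b/2}$. Thus $g(s)=z(s)g(0)z(s)^{-1}$, where $z'=Xz$ and $z(0)=1$. So the oscillation of $\alpha'$ on $E_\gamma$ is $\lesssim e^{-b/2}$.

Summing over $\delta$, we find that both the count and \eqref{osc} are $\lesssim e^{2\rho_0(H)-b/2d}$. For large $C_0$, the suppressed factor is at most $e^{b/4d}$.
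\end{proof}

\begin{proof}[Proof of Proposition \ref{main}]
In (ii) we may suppose that $\beta\in\Sigma_0^P$. Right translation of $x$ by the split component of $P$ changes neither $\beta(H)$, nor $e^{-2\rho_0(H)}\Psi_P$, nor $e^{-2\rho_0(H)}\Psi_{P\cap Q}$. We may therefore arrange that the simple roots outside $\Sigma_0^P$ are at least $|\beta(H)|$ at $H$. In particular, $x$ is reduced. In (i), put $P=G$.

If $\beta(H)<C_0^{r+1}\ell$, then Lemma \ref{count}(i) suffices. Otherwise, one of the $r+1$ open intervals
\[
\big(C_0^{-j-1}\beta(H),\ C_0^{-j}\beta(H)\big)\qquad(0\le j\le r)
\]
contains the value of no simple root. Call it $(m,b)$, and define $R$ by the simple roots that are at most $m$. Then $R\subset P\cap Q$ and $b\gg\beta(H)$. An element induced by $R$ is induced by $Q$, so Lemma \ref{gap} gives (i). Applied to $P$ and to $P\cap Q$, it gives (ii).
\end{proof}

\section{Analysis of $\bK(T:\alpha:\Delta)$}

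Our aim in this \S\ is to show that the distribution
\[
\bK(T:\alpha:\Delta)=\int_{G/\Gamma}\sum_P\epsilon_P\,\hat\tau_P(H_P(x)-T_P)\,\Psi_P(x)\,dx
\]
of [11-(c), 11-(d)] has a density with respect to $\nu$, and to find that density. The sum is over all cuspidal $P$.

For $\gamma\in\Gamma$, let $\cQ(\gamma)$ be the finite set of maximal proper cuspidal parabolics that induce $\gamma$. Let $\chi_\gamma(x,T)$ be $1$ if $h_Q(x)\le t_Q$ for all $Q\in\cQ(\gamma)$, and $0$ otherwise. Clearly $\chi_\gamma\ge F$. Define two positive measures by
\begin{align*}
\mu^T(\alpha)&=\int_{G/\Gamma}\sum_{\gamma\in\Delta}\alpha(x\gamma x^{-1})F(x,T)\,dx,\\
\tilde\mu^T(\alpha)&=\int_{G/\Gamma}\sum_{\gamma\in\Delta}\alpha(x\gamma x^{-1})\chi_\gamma(x,T)\,dx .
\end{align*}
By Lemmas \ref{count}(i) and \ref{part}(i), together with \eqref{int}, we have for large $T$
\begin{equation}\label{crude}
\mu^T(gB_1)\ll t^r\qquad\text{uniformly in }g .
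\end{equation}

\begin{lemma}\label{approx}
Let $T$ be large.

\textup{(i)} If $\alpha$ is of type $\ell$, then the integral defining $\bK(T:\alpha:\Delta)$ converges absolutely, and $\bK(T:\alpha:\Delta)-\mu^T(\alpha)\ll e^{C\ell-\eps t}$.

\textup{(ii)} The positive measure $\tilde\mu^T-\mu^T$ has mass $\ll e^{C\ell-\eps t}$ on $B_\ell$.
\end{lemma}

\begin{proof}
(i) By Lemma \ref{part}(ii), the integrand is
\[
\sum_RF^R(x,T)\sum_{P\supset R}\epsilon_P\,\tau_R^P(Y_R)\,\hat\tau_P(Y_P)\,\Psi_P(x).
\]
The term $R=G$ gives $\mu^T(\alpha)$. Consider a nonzero term with $R\ne G$. Since $\tau_R^P\hat\tau_P\le\hat\tau_R\le\hat\tau_P$, we have $\hat\tau_R(Y_R)=1$, and the inner sum is $\sum_{R\subset P\subset P'}\epsilon_P\Psi_P(x)$. Here $\Sigma_R^{P'}$ consists of the simple roots that are positive at $Y_R$.

Write $Y_R=\sum c_\beta\beta$, where $\beta\in\Sigma_R$ and $c_\beta>0$. Then $|Y_R|^2=\sum c_\beta\beta(Y_R)$, so some $\beta\in\Sigma_R^{P'}$ has $\beta(Y_R)\gg|Y_R|$. Choose $P_0$ so that $x$ is reduced for it within $R$. By Lemma \ref{part}(i), $x$ is reduced within $P'$, and
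\[
\beta(H)\gg t+|Y_R|\gg t+|H| .
\]
Pair each $P\not\subset Q_\beta$ with $P\cap Q_\beta$. Proposition \ref{main}(ii) bounds our term by a multiple of
\begin{equation}\label{major}
\exp\big(2\rho_0(H)+C\ell-\eps(t+|H|)\big).
\end{equation}
Each $P_0$ serves for at most $2^r$ groups $R$. Sum \eqref{major} over all $P_0$ and integrate over $G/\Gamma$. By \eqref{int}, the result is $O(e^{C\ell-\eps t})$.

(ii) If $F(x,T)=0$, then $F^R(x,T)\tau_R(Y_R)=1$ for some $R\ne G$. Choose $\beta$ and $P_0$ as above. Now $x$ is reduced, and $h_Q(x)>t_Q$ for $Q=Q_\beta$. So $\chi_\gamma(x,T)=0$ whenever $Q$ induces $\gamma$. By Proposition \ref{main}(i), the integrand is again bounded by \eqref{major}.
\end{proof}

We next vary $T$ and conjugate $\alpha$, following [1-(b), \S\S2--3]. Put
\[
\Phi_P(H,X)=\sum_{P'\supset P}\epsilon_{P'}\,\tau_P^{P'}(H)\,\hat\tau_{P'}(H-X)\qquad(H,X\in\fa_P).
\]
By [1-(b), \S2], this function has bounded support in $H$, locally uniformly in $X$. Its integral
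\[
p_P(X)=\int_{\fa_P}\Phi_P(H,X)\,dH
\]
is a homogeneous polynomial of degree $\dim\fa_P$, the \emph{Arthur polynomial}, and $p_G=1$. Moreover
\begin{equation}\label{gamma}
\hat\tau_R(H-X)=\sum_{P\supset R}\epsilon_P\,\hat\tau_R^P(H)\,\Phi_P(H_P,X_P),
\end{equation}
where $H_P$ and $X_P$ are the projections to $\fa_P$. For $y\in G$, $k\in K$ and $v\in M$, put
\[
\alpha^y(g)=\alpha(y^{-1}gy),\qquad\alpha_k(v)=\int_N\alpha(kvnk^{-1})\,dn .
\]

\begin{lemma}\label{var}
Let $\alpha$ be of type $\ell$. Then $\bK(T:\alpha:\Delta)$ converges for every $T$ and is a polynomial in $T$ of degree at most $r$. Moreover
\[
\bK(T:\alpha^y:\Delta)=\sum_{P\bmod\Gamma}\int_Kp_P\big(T_P-H_P^0(yk)\big)\,\bK^M(0:\alpha_k:\Delta_M)\,dk .
\]
\end{lemma}

\begin{proof}
In the integral for $\bK(T'+T:\alpha^y:\Delta)$, replace $x$ by $yx$. Apply \eqref{gamma} with $H=H_R(x)-T'_R$ and $X=T_R-H_R(yx)+H_R(x)$. If $x\in kP$, then $X_P=T_P-H^0_P(yk)$. On collecting the $\Gamma$-conjugates of $P$, we get the sum over $P$ modulo $\Gamma$ of
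\[
\int_{G/\Gamma\cap P}\Phi_P\big(H_P(x)-T'_P,\ T_P-H_P^0(yk)\big)\sum_{R\subset P}\epsilon_R\epsilon_P\,\hat\tau_R^P(H_R(x)-T'_R)\,\Psi_R(x)\,dx .
\]
For $x=kman$, the kernel $\Psi_R(x)$ is $e^{-2\rho_P(\log a)}$ times the corresponding kernel for $(M,\Delta_M,\alpha_k)$ at $m$. By \eqref{iwasawa}, the integral equals
\[
\int_Kp_P\big(T_P-H_P^0(yk)\big)\,\bK^M(T':\alpha_k:\Delta_M)\,dk .
\]
Uniformly in $k$, $\alpha_k$ is a multiple of a function of some type $\ell'$ on $M$. For large $T'$, the calculation is therefore justified by Lemma \ref{approx}(i), applied to the groups $M$. With $y=1$ this proves the first assertion, for $G$ and equally for each $M$. The calculation is then valid for $T'=0$ as well.
\end{proof}

Unfolding the definition of $\tilde\mu^T$, we have $\tilde\mu^T=V(\cdot,T)\,\nu$, where
\begin{equation}\label{V}
V(u,T)=\sum_{\{\gamma\}_\Gamma\subset\Delta\cap\{u\}_G}\ \int_{G_\gamma/\Gamma_\gamma}\chi_\gamma(x_\gamma z,T)\,dz\qquad(x_\gamma\gamma x_\gamma^{-1}=u).
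\end{equation}
By \eqref{lip},
\begin{equation}\label{sandwich}
V(yuy^{-1},T)\le V(u,T+C\sigma(y)\rho).
\end{equation}
In particular, $V$ is invariant under conjugation by $K$.

\begin{proposition}\label{TV}
There is a function $w(u,T)$, polynomial of degree at most $r$ in $T$ and $\nu$-integrable on each $B_\ell$, such that for large $T$
\[
\int_{B_\ell}|V(u,T)-w(u,T)|\,d\nu(u)\ll e^{C\ell-\eps t}.
\]
If $\alpha$ is of type $\ell$, then $\bK(T:\alpha:\Delta)=\int\alpha(u)w(u,T)\,d\nu(u)$ for all $T$.
\end{proposition}

\begin{proof}
Let $\alpha$ be any Borel function with $|\alpha|\le1$ that vanishes off $B_\ell$. For small $\eta$, let $\psi_\eta\ge0$ be smooth, of integral $1$, supported within distance $\eta$ of $1$, and with first derivatives of $L^1$-norm $O(\eta^{-1})$. Then $\alpha_\eta=\int\psi_\eta(y)\alpha^y\,dy$ is $O(\eta^{-1})$ times a function of type $\ell+2$.

Put $T^\pm=T\pm C\eta\rho$. By \eqref{lip}, $|\mu^T(\alpha)-\mu^T(\alpha_\eta)|$ is at most the integral of $\#(x\Gamma x^{-1}\cap B_\ell)$ over the set where $F(x,T^+)=1$ and $F(x,T^-)=0$. For such an $x$, Lemma \ref{part} applied to $T^-$ provides a $P_0$ for which $x$ is reduced and a maximal $Q\supset P_0$ with $h_Q(x)>t_Q^-$. Since $F(x,T^+)=1$, we also have $h_Q(x)\le t_Q^+$ and $|H_0(x)|\ll t$. Thus $H_0(x)$ is confined to a set of volume $O(\eta t^r)$. By Lemmas \ref{count}(i) and \ref{approx},
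\[
\tilde\mu^T(\alpha)-\bK(T:\alpha_\eta:\Delta)\ll e^{C\ell}\big(\eta t^r+\eta^{-1}e^{-\eps t}\big).
\]
Let $n$ be a large integer and take $\eta=e^{-\eps n/2}$. We conclude, with a smaller $\eps$, that on any ball of fixed radius about $n\rho$ the function $T\mapsto\tilde\mu^T(\alpha)$ is within $O(e^{C\ell-\eps n})$ of a polynomial of degree at most $r$. The bound is uniform in $\alpha$.

Fix points $X_j$ at which interpolation by polynomials of degree at most $r$ is uniquely possible. Let $w_n(u,\cdot)$ interpolate $V(u,\cdot)$ at the points $n\rho+X_j$. Interpolation reproduces polynomials, so $\int\alpha\,(V-w_n)\,d\nu\ll e^{C\ell-\eps n}$ on the same balls. Taking the supremum over $\alpha$, we get
\[
\|V(\cdot,T)-w_n(\cdot,T)\|_{L^1(B_\ell,\nu)}\ll e^{C\ell-\eps n}\qquad(T-n\rho\text{ bounded}).
\]
Therefore the $L^1$-valued polynomial $w_{n+1}-w_n$ is $O(e^{C\ell-\eps n})$ on the unit ball about $n\rho$. It is then $O((n+|T|)^re^{C\ell-\eps n})$ at every $T$. So the $w_n$ converge to a polynomial $w$, which satisfies the stated estimate.

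If $\alpha$ is of type $\ell$, then $\bK(T:\alpha:\Delta)-\int\alpha w\,d\nu$ is a polynomial in $T$. By Lemma \ref{approx}, it tends to $0$ along every ray $X+t\rho$. Hence it vanishes.
\end{proof}

[Note: Together with Lemma \ref{approx}(ii), this gives statement (1) of the Introduction.]

So far $w$ is defined only almost everywhere on each class. We can do better.

\begin{theorem}\label{point}
The function $w$ can be taken smooth on each conjugacy class. With this choice, for every $u\in G$ and large $T$,
\begin{equation}\label{asym}
V(u,T)=w(u,T)+O_u(e^{-\eps t}),
\end{equation}
and for all $u$, $y$ and $T$,
\begin{equation}\label{struct}
w(yuy^{-1},T)=\sum_{P\bmod\Gamma}\ \sum_{k\in I(u,P)}w^M(u_k,0)\,p_P\big(T_P-H_P^0(yk)\big).
\end{equation}
Here $w^M$ is attached to $(M,\Gamma_M,\Delta_M)$.
\end{theorem}

\begin{proof}
We argue by induction on $r$. For $P\ne G$, the function $w^M$ is then smooth on classes. By \eqref{asym}, it is invariant under conjugation by $K\cap P$.

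Fix $y$. Multiply either side of \eqref{struct} by $\alpha(u)$, where $\alpha\in C_c^\infty(G)$, and integrate against $\nu$. By Proposition \ref{TV} and Lemma \ref{ind}, both integrals converge absolutely, and they are the two sides of the identity in Lemma \ref{var}. So \eqref{struct} holds for $\nu$-almost all $u$.

By Fubini, each class contains a point $u$ at which \eqref{struct} holds for almost all $y$. The right side is smooth in $y$. Hence $w$ agrees almost everywhere on the class with a smooth function, and we replace it by that function. Both sides of \eqref{struct} are now continuous as $u$ moves in its class. For the right side, this is because $I(zuz^{-1},P)=z\cdot I(u,P)$ in $G/P$. So \eqref{struct} holds everywhere.

For \eqref{asym}, let $O_\eta=\{e^Xue^{-X}:|X|\le\eta\}$, so that $\nu(O_\eta)\gg_u\eta^{\dim G}$. By \eqref{sandwich}, $V(u,T)$ lies between the mean values over $O_\eta$ of $V(\cdot,T-C\eta\rho)$ and $V(\cdot,T+C\eta\rho)$. By Proposition \ref{TV} and the smoothness of $w$, both means are
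\[
w(u,T)+O_u\big(\eta t^r+\eta^{-\dim G}e^{-\eps t}\big).
\]
Take $\eta=\exp(-\eps t/(1+\dim G))$.
\end{proof}

\section{Passage to Explicit Form}

It remains to express the numbers $w^M(u_k,0)$ through covolumes of centralizers. This is possible because $\chi_\gamma$, unlike $F$, is almost invariant under $G_\gamma$.

The group $G_\gamma$ permutes the finitely many parabolics that induce $\gamma$. So
\[
G_\gamma'=G_\gamma\cap\bigcap_{Q\in\cQ(\gamma)}Q
\]
has finite index in $G_\gamma$. The map
\[
G_\gamma'\to\R^{\cQ(\gamma)},\qquad z\mapsto\big(h_Q(xz)-h_Q(x)\big)_Q,
\]
is a homomorphism independent of $x$. Its kernel $G^1_\gamma$ contains $\Gamma_\gamma'=\Gamma\cap G_\gamma'$. Its image $\fa_\gamma$ is a vector subspace, because $G_\gamma$ has finitely many components. Choose Haar measures on $G_\gamma^1$ and $\fa_\gamma$ compatible with that of $G_\gamma$, and put
\[
c(\gamma)=\frac{\vol(G_\gamma^1/\Gamma_\gamma')}{[\Gamma_\gamma:\Gamma_\gamma']},\qquad
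v_\gamma(x,T)=\vol\{Y\in\fa_\gamma:h_Q(x)+Y_Q\le t_Q\text{ for all }Q\in\cQ(\gamma)\}.
\]
Then \eqref{V} reads
\begin{equation}\label{Vexp}
V(u,T)=\sum_{\{\gamma\}_\Gamma\subset\Delta\cap\{u\}_G}c(\gamma)\sum_xv_\gamma(x,T),
\end{equation}
where $x$ runs through the finitely many elements of $G/G_\gamma'$ with $x\gamma x^{-1}=u$. By \eqref{asym}, this is finite for all large $T$. Hence every $c(\gamma)$ is finite and the polyhedra are bounded.

With the same ranges of summation, the series of the Introduction is
\begin{equation}\label{zeta}
\zeta^G(u,s)=\sum_{\{\gamma\}_\Gamma}c(\gamma)\sum_x\int_{\fa_\gamma}\exp\Big(-s\max\big\{0,\ h_Q(x)+Y_Q\ \ (Q\in\cQ(\gamma))\big\}\Big)\,dY .
\end{equation}
For real $s>0$, Tonelli's theorem gives
\[
\zeta^G(u,s)=s\int_0^\infty V(u,t\rho)\,e^{-st}\,dt .
\]
Insert \eqref{asym}. A monomial $t^j$ in $w(u,t\rho)$ contributes $j!\,s^{-j}$. The remainder contributes $s$ times a function holomorphic for $\re s>-\eps$. The constant term of the Laurent expansion at $s=0$, which we denote by $\CT$, is therefore $w(u,0)$. The same applies to each $(M,\Gamma_M,\Delta_M)$. In view of Proposition \ref{TV} and \eqref{struct}, we have proved:

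\begin{theorem}\label{final}
Let $\Delta$ be as in \S4; for example, $\Delta=\Gamma$, or $\Delta=\Gamma_{\cC,\cC_0}$ with any $\cC\succeq\cC_0$.

\textup{(i)} For every $u\in G$, the series \eqref{zeta} converges absolutely for $\re s>0$. It continues meromorphically to $\re s>-\eps$, with no pole other than $s=0$. Put $a^G(u)=\CT\zeta^G(u,s)$, and define $a^M$ likewise from $(M,\Gamma_M,\Delta_M)$. Then
\[
\zeta^G(u,s)=\sum_{P\bmod\Gamma}\ \sum_{k\in I(u,P)}a^M(u_k)\,\frac{(\dim\fa_P)!\ p_P(\rho_P)}{s^{\dim\fa_P}}+O(s).
\]

\textup{(ii)} For every $\alpha\in C_c^\infty(G)$ and every $T$, $\bK(T:\alpha:\Delta)$ is equal to
\[
\sum_{\{u\}_G}\int_{G/G_u}\alpha(xux^{-1})\Big(\sum_{P\bmod\Gamma}\ \sum_{k\in I(u,P)}a^M(u_k)\,p_P\big(T_P-H_P^0(xk)\big)\Big)dx .
\]
The outer sum is over the conjugacy classes of $G$ that meet $\Delta$. The weight in parentheses is right $G_u$-invariant. The outer sum and the integrals converge absolutely.
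\end{theorem}

\begin{remark}
Take $\Delta=\Gamma_{\cC_0,\cC_0}$. By [11-(d), \S3], the cuspidal parabolics containing $\gamma\in\Delta$ are those containing the Levi subgroup $L_0(\gamma)$. All of them induce $\gamma$, since $\Ad\gamma-1$ is invertible on $\fn$. So $G_\gamma'=G_\gamma\cap L_0(\gamma)$, and for large $T$ the number $v_\gamma(x,T)$ is the volume of the convex hull used there. By [11-(d), Proposition 3.3], the sum \eqref{Vexp} is finite. It is thus a polynomial for large $T$ and equals $w$. This recovers Theorem 5.4 of [11-(d)], including the factor $[\Gamma_\gamma:\Gamma_\gamma\cap L_0(\gamma)]^{-1}$.

At the other extreme, suppose that $\cQ(\gamma)$ is empty for all $\gamma\in\Delta\cap\{u\}_G$. Then the weight is the constant $\sum\vol(G_\gamma/\Gamma_\gamma)$, and this series converges.
\end{remark}

\begin{example}
Let $G=Sp_{2n}(\R)$ with $n\ne2$, let $\Delta=\Gamma=Sp_{2n}(\Z)$, and let $u=\left(\begin{smallmatrix}1&S_0\\0&1\end{smallmatrix}\right)$, where $S_0$ is diagonal with entries $\pm1$. The $\Gamma$-classes in $\Gamma\cap\{u\}_G$ correspond to the $GL_n(\Z)$-classes of integral symmetric matrices $S$ with the signature of $S_0$. The centralizer is $O(S)\ltimes N$, where $N$ is the unipotent radical of the Siegel parabolic $Q$. Its identity component stabilizes exactly one nonzero isotropic subspace, and $X\mapsto XS+S\,{}^tX$ maps onto the symmetric matrices. Hence $\cQ(\gamma)=\{Q\}$ and $\fa_\gamma=0$.

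Choose $g$ with $gS\,{}^tg=S_0$, and let $m(S)=\vol\big(O(S_0)/gO(S,\Z)g^{-1}\big)$. If $h_Q(1)=0$, then there are positive constants $c$ and $\kappa$ such that
\[
\zeta^G(u,s)=c\sum_Sm(S)\,|\det S|^{-\frac{n+1}2-\kappa s}.
\]
So $a^G(u)$ is $c$ times the constant term at $(n+1)/2$ of Shintani's zeta function of symmetric matrices [12]. For $n=1$ it is a multiple of Euler's constant, as in Selberg's formula.
\end{example}

\section{Test Functions without Compact Support}

In this \S\ we bound the measure $w\,\nu$ at infinity and so enlarge the domain of Theorem \ref{final}. Put $r_*=0$ if $G$ is connected and semisimple without compact factors and $\Gamma$ is irreducible. Otherwise put $r_*=r$.

\begin{theorem}
For each $T$,
\[
\int_{gB_1}|w(u,T)|\,d\nu(u)\ll(1+\sigma(g))^{r_*}\qquad(g\in G).
\]
Consequently, every Borel function $\alpha$ satisfies
\[
\sum_{\{u\}_G}\int_{G/G_u}\big|\alpha(xux^{-1})\,w(xux^{-1},T)\big|\,dx\ll\int_G\Big(\sup_{gB_1}|\alpha|\Big)(1+\sigma(g))^{r_*}\,dg .
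\]
\end{theorem}

[Note: By the Sobolev inequality on $B_1$, the right side is a continuous seminorm on Harish-Chandra's $L^1$-Schwartz space. If $r_*=0$, it is a continuous seminorm on the space of smooth functions whose left invariant derivatives are all integrable, which is the archimedean form of the space in [6-(a)].]

\begin{proof}
The second inequality follows from the first by integration over $g$. For the first, put $\ell=1+\sigma(g)$, and let $\alpha$ vanish off $gB_1$, with $|\alpha|\le1$. The function $q(t)=\int\alpha\,w(\cdot,T+t\rho)\,d\nu$ is a polynomial of degree at most $r$. Take $C_1$ large. By Lemma \ref{approx}(ii) and Proposition \ref{TV}, $q(t)=\mu^{T+t\rho}(\alpha)+O(1)$ for $t\ge C_1\ell$. By rescaling the variable, we have
\begin{equation}\label{extra}
|q(0)|\ll\sup_{C_1\ell\le t\le2C_1\ell}|q(t)|\ll1+\mu^{T+2C_1\ell\rho}(gB_1).
\end{equation}
By \eqref{crude}, this is $O(\ell^r)$.

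It remains to treat an irreducible nonuniform lattice in a semisimple $G$. Let $\pi$ be the representation of $G$ on $L^2(G/\Gamma)$. By Kleinbock and Margulis [9, Theorems 1.12 and 3.4], there is a $\kappa>0$ such that
\[
|(\pi(g)\phi,\phi)|\ll e^{-\kappa\sigma(g)}\|\phi\|^2
\]
for every $K$-fixed $\phi$ of mean zero. (Such a $\phi$ descends to the adjoint group.) Put $\phi_x(z)=\#(z\Gamma x^{-1}\cap B_2)$. This function is $K$-fixed and has integral $\vol(B_2)$. Unfolding gives
\[
(\pi(g)\phi_x,\phi_x)=\sum_{\gamma\in\Gamma}f_g(x\gamma x^{-1}),\qquad f_g(h)=\vol\{b\in B_2:g^{-1}bh\in B_2\}.
\]
Let $x$ be reduced. Taking $g=1$ and using Lemma \ref{count}(i), we get $\|\phi_x\|^2\ll e^{2\rho_0(H)}$. Hence
\begin{equation}\label{mix}
\sum_{\gamma\in\Gamma}f_g(x\gamma x^{-1})\ll1+e^{-\kappa\sigma(g)+2\rho_0(H)}.
\end{equation}

The measure $\mu^{T+t\rho}$ is invariant under conjugation by $K$, and $B_1K=B_1$. So we may replace the characteristic function of $gB_1$ by the function $h\mapsto\vol\{k\in K:kh\in gB_1\}$. We claim that this function is $\ll f_g$. Write $g=k_1ak_2$, with $a$ in the closed positive chamber of an Iwasawa decomposition $G=A_*N_*K$. There is a neighborhood $U_*$ of $1$ in $A_*N_*$, independent of $a$, such that $U_*\cup a^{-1}U_*a\subset B_1$. If $kh\in gB_1$ and $p\in U_*$, then $b=k_1pk_1^{-1}k$ lies in $B_2$ and $g^{-1}bh\in B_2$. This proves the claim.

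Integrating \eqref{mix} against $F$, we obtain $\mu^{T+t\rho}(gB_1)\ll1+t^re^{-\kappa\sigma(g)}$. The right side of \eqref{extra} is therefore bounded.
\end{proof}

\section{The Adelic Case}

We conclude by giving the corresponding formula in Arthur's setting.

Let $\bG$ be a connected reductive group over $\Q$; restriction of scalars covers number fields. For a standard parabolic $P$, let $H_P(x)$ be Arthur's height of $x^{-1}\in\bG(\A)^1$. Extend the heights and the parameters $T$ to all rational parabolics by $\bG(\Q)$-equivariance. Define $h_Q$, $t_Q$, $F$, $\cQ(\gamma)$ and $\chi_\gamma$ as before, with rational parabolics in place of cuspidal ones.

Call two elements of $\bG(\Q)$ equivalent if they are conjugate over $\overline\Q$ and their semisimple parts are conjugate over $\Q$. Let $\fo$ be an equivalence class and let $f\in C_c^\infty(\bG(\A)^1)$. The contribution $J_\fo^T(f)$ of $\fo$ to the trace formula is a polynomial in $T$. By [6-(a)], and by [1-(c)] in the unipotent case, it satisfies for large $T$
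\begin{equation}\label{FL}
\int_{\bG(\A)^1/\bG(\Q)}F(x,T)\sum_{\gamma\in\fo}f(x\gamma x^{-1})\,dx=J_\fo^T(f)+O_f(e^{-\eps t}).
\end{equation}
Summing over the $\bG(\Q)$-conjugacy classes in $\fo$, put
\[
Z_\fo^T(f,s)=\sum_{\{\gamma\}}\int_{\bG(\A)^1/\bG_\gamma(\Q)}f(x\gamma x^{-1})\exp\Big(-s\max\big\{0,\ h_Q(x)-t_Q\ \ (Q\in\cQ(\gamma))\big\}\Big)dx .
\]
Each $Q\in\cQ(\gamma)$ contains $\bG_\gamma^0$, so the integrand is right invariant under $\bG_\gamma^0(\A)^1$. Every term is thus $\vol(\bG_\gamma^0(\A)^1/\bG_\gamma^0(\Q))$ times a weighted orbital integral.

\begin{theorem}
For all $\fo$, $f$ and $T$, the series $Z_\fo^T(f,s)$ converges absolutely for $\re s>0$ and continues meromorphically to $\re s>-\eps$. Moreover
\[
J_\fo^T(f)=\CT Z_\fo^T(f,s).
\]
\end{theorem}

\begin{proof}
It suffices to show that replacing $F$ by $\chi_\gamma$ in \eqref{FL} produces an error $O_f(e^{-\eps t})$, even with $|f|$ in place of $f$. We can then take the Laplace transform along $T+t\rho$, as in \S6. The proof of Lemma \ref{approx}(ii) applies, with Arthur's partition [1-(a), Lemma 6.4], once we have the analogue of Proposition \ref{main}(i).

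So let $x=y_0a$ be reduced, with $a=\exp(-H)$ and $y_0$ in a compact set, and let $Q=Q_\beta=LN$. If $f(x\gamma x^{-1})\ne0$, then $a\gamma a^{-1}$ lies in a fixed compact subset of $\bG(\A)$. In particular, $\gamma$ has bounded denominators. For large $\beta(H)$, the entries of $\Ad\gamma$ that carry $\mathfrak q$ out of itself must then vanish, so $\gamma\in Q$. Write $\gamma=\delta\exp Z$ with $\delta\in L(\Q)$ and $Z\in\fn(\Q)$.

The elements $\delta$ lie in finitely many cosets of an arithmetic subgroup of $L$. By Lemma \ref{count}(i), there are $O(e^{2\rho_0(H)-2\rho_Q(H)})$ of them. In a suitable rational basis of root vectors, $Z$ is an integer point of a box. The box has volume $O(e^{2\rho_Q(H)})$, and all its sides are $\gg e^{\beta(H)}$. By (I1), for each $\delta$ the $Z$ for which $Q$ does not induce $\gamma$ are zeros of a nonzero polynomial of bounded degree, namely a minor as in Lemma \ref{dioph}. Such a polynomial vanishes at a proportion $O(e^{-\beta(H)})$ of the integer points of the box. So at most $O(e^{2\rho_0(H)-\beta(H)})$ of our $\gamma$ fail to be induced by $Q$, as required.
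\end{proof}

Finally let $\fo$ be unipotent, let $S$ be a sufficiently large finite set of places containing $\infty$, and let $T_0$ be Arthur's distinguished parameter. The fine expansion of [1-(c), \S8] states that, for $f\in C_c^\infty(\bG(\Q_S)^1)$,
\[
J_\fo^{T_0}(f\otimes1^S)=\sum_M\frac{|W^M|}{|W^G|}\sum_va^M(S,v)\,J_M(v,f).
\]
Here $M$ runs through the semistandard Levi subgroups, $W^M$ is the Weyl group, and $v$ runs through the $M(\Q_S)$-classes of rational unipotent elements of $M$ whose induced class is $\fo$. The $\bG(\Q_S)$-classes within a geometric class are relatively open. So, given $u\in\fo$, we can choose $f$ with $J_G(u,f)=1$ whose orbital integrals over the other such classes vanish. Hence:

\begin{corollary}
For every connected reductive $\bG$, every rational unipotent $u$, and $f$ as above,
\[
a^G(S,u)=\CT Z_\fo^{T_0}(f\otimes1^S,s)-\sum_{M\ne G}\frac{|W^M|}{|W^G|}\sum_va^M(S,v)\,J_M(v,f).
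\]
\end{corollary}

\section*{References}
\begingroup
\setlength{\parindent}{0pt}\setlength{\parskip}{4pt}\small

Arthur, J.:\\
{[1-(a)]} A trace formula for reductive groups I, \emph{Duke Math. J.} \textbf{45} (1978), 911--952.\\
{[1-(b)]} The trace formula in invariant form, \emph{Ann. of Math.} \textbf{114} (1981), 1--74.\\
{[1-(c)]} A measure on the unipotent variety, \emph{Canad. J. Math.} \textbf{37} (1985), 1237--1274.\\
{[1-(d)]} On a family of distributions obtained from orbits, \emph{Canad. J. Math.} \textbf{38} (1986), 179--214.

Bhargava, M.:\\
{[2]} The density of discriminants of quartic rings and fields, \emph{Ann. of Math.} \textbf{162} (2005), 1031--1063.

Brudnyi, Yu. A., and Ganzburg, M. I.:\\
{[3]} On an extremal problem for polynomials in $n$ variables, \emph{Math. USSR-Izv.} \textbf{7} (1973), 345--356.

Chaudouard, P.-H.:\\
{[4-(a)]} Sur la contribution unipotente dans la formule des traces d'Arthur pour les groupes g\'en\'eraux lin\'eaires, \emph{Israel J. Math.} \textbf{218} (2017), 175--271.\\
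{[4-(b)]} Les contributions unipotentes dans la formule des traces d'Arthur, arXiv:2612.35143.

Finis, T., Hoffmann, W., and Wakatsuki, S.:\\
{[5]} The subregular unipotent contribution to the geometric side of the Arthur trace formula for the split exceptional group $G_2$, in \emph{Geometric Aspects of the Trace Formula}, Springer, 2018; arXiv:1706.00964.

Finis, T., and Lapid, E.:\\
{[6-(a)]} On the continuity of the geometric side of the trace formula, \emph{Acta Math. Vietnam.} \textbf{41} (2016), 425--455.\\
{[6-(b)]} On the convergence of zeta functions of prehomogeneous vector spaces, arXiv:2405.04153.

Hoffmann, W.:\\
{[7-(a)]} The nonsemisimple term in the trace formula for rank one lattices, \emph{J. Reine Angew. Math.} \textbf{379} (1987), 1--21.\\
{[7-(b)]} The trace formula and prehomogeneous vector spaces, in \emph{Families of Automorphic Forms and the Trace Formula}, Springer, 2016; arXiv:1412.8673.

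Hoffmann, W., and Wakatsuki, S.:\\
{[8]} On the geometric side of the Arthur trace formula for the symplectic group of rank 2, \emph{Mem. Amer. Math. Soc.} \textbf{255} (2018).

Kleinbock, D. Y., and Margulis, G. A.:\\
{[9]} Logarithm laws for flows on homogeneous spaces, \emph{Invent. Math.} \textbf{138} (1999), 451--494.

Lusztig, G., and Spaltenstein, N.:\\
{[10]} Induced unipotent classes, \emph{J. London Math. Soc.} \textbf{19} (1979), 41--52.

Osborne, M. S., and Warner, G.:\\
{[11-(a)]} \emph{The Theory of Eisenstein Systems}, Academic Press, New York, 1981.\\
{[11-(b)]} The Selberg trace formula II, \emph{Pacific J. Math.} \textbf{106} (1983), 307--496.\\
{[11-(c)]} The Selberg trace formula VI, \emph{Amer. J. Math.} \textbf{107} (1985), 1369--1437.\\
{[11-(d)]} The Selberg trace formula IX: Contribution from the conjugacy classes (the regular case), arXiv:2010.11318.

Shintani, T.:\\
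{[12]} On zeta-functions associated with the vector space of quadratic forms, \emph{J. Fac. Sci. Univ. Tokyo Sect. IA} \textbf{22} (1975), 25--65.

Wong, T. A.:\\
{[13]} A weighted invariant trace formula, arXiv:2105.08754.
\endgroup

\end{document}
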